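\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hess}{\operatorname{Hess}}
\numberwithin{equation}{section}

\begin{document}
\title[Harmonic Homotopy Equivalences Fold]
{Harmonic Homotopy Equivalences Fold\\ in Every Dimension at Least Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(f\) be a homotopy equivalence between closed negatively curved
manifolds of dimension at least three. We show that arbitrarily
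\(C^0\)-small changes of the two metrics, which keep the curvature
negative, make the Jacobian of the harmonic representative of \(f\) change
sign. On a finite cover of any closed hyperbolic manifold, the same happens
with a hyperbolic target and an almost hyperbolic domain. This disproves
the Lawson--Yau conjecture on harmonic maps in the remaining dimensions
three, four and five. It also shows that, in every dimension at least
three, a harmonic homotopy equivalence need not be cellular.
\end{abstract}

\maketitle
\tableofcontents

% ================================================================
\section{Introduction}
% ================================================================

In this paper \(M\) and \(N\) are closed connected manifolds of dimension
\(n\geq3\) which admit metrics of negative sectional curvature, and
\(f:M\to N\) is a homotopy equivalence. Given such metrics \(g\) on \(M\)
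and \(h\) on \(N\), the theorems of Eells--Sampson \cite{ES} and Hartman
\cite{Hartman} provide exactly one harmonic map
\[
u_{g,h}:(M,g)\longrightarrow(N,h)
\]
homotopic to \(f\).

If both metrics are hyperbolic, then \(u_{g,h}\) is an isometry by Mostow's
theorem \cite{Mostow}. Xu \cite{Xu} recently proved this by studying
\(u_{g,h}\) itself. An older and larger hope was that the harmonic
representative would also yield rigidity in variable curvature. Lawson and
Yau conjectured that \(u_{g,h}\) is always a diffeomorphism; see the survey
\cite{FJOsurvey}. Problem~111 of Yau's list \cite{YauProblems} asks whether
it is at least injective when \(f\) is a diffeomorphism. For surfaces both
statements are true, by Schoen--Yau \cite{SYsurfaces} and Sampson
\cite{Sampson}.

In high dimensions they are false. Farrell--Jones \cite{FJ} and Ontaneda
\cite{Ontaneda} found negatively curved manifolds that are homeomorphic but
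not diffeomorphic. For \(n\geq6\), Farrell--Jones--Ontaneda \cite{FJO}
obtained harmonic homotopy equivalences that are not injective, and
Farrell--Ontaneda--Raghunathan \cite{FOR} obtained examples homotopic to
diffeomorphisms. Farrell--Ontaneda \cite{FO} then gave examples which are
not diffeomorphisms but are cellular. This leads to the question whether
\(u_{g,h}\) is always cellular.

These constructions use exotic smooth or piecewise linear structures on
specially chosen manifolds. Nothing of the kind exists in dimension three.
We know of no earlier counterexample for \(n=3,4,5\), and of no earlier
noncellular example in any dimension.

Orient the universal covers so that the lift of \(f\) has degree one. We
say that \(u_{g,h}\) \emph{folds} if the Jacobian of its lift takes both
signs. The main theorem says that folding has nothing to do with the
topology of \(M\): it occurs on every manifold, near every pair of metrics.

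\begin{theorem}\label{thm:main}
Let \(f:(M,g)\to(N,h)\) be a homotopy equivalence between closed negatively
curved manifolds of dimension \(n\geq3\), and let \(\delta>0\). There are
smooth negatively curved metrics \(g'\) on \(M\) and \(h'\) on \(N\) such
that
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(|g'-g|_g<\delta\) and \(|h'-h|_h<\delta\) everywhere;
\item each new metric equals the old one outside a ball of radius
\(\delta\);
\item the harmonic map \(u_{g',h'}\) folds.
\end{enumerate}
\end{theorem}

In particular, folding occurs arbitrarily close to the hyperbolic pairs,
for which the harmonic map is an isometry. Theorem~\ref{thm:main} gives no
lower bound for the new curvatures. The second theorem shows that no
pinching hypothesis restores the conjecture.

\begin{theorem}\label{thm:pinched}
For every \(n\geq3\) and \(\delta>0\) there is \(R_0>0\) with the following
property. Let \((M,h)\) be a closed hyperbolic \(n\)-manifold containing an
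embedded ball of radius \(R_0\). Then there is a metric \(g\), equal to
\(h\) outside this ball and with sectional curvature
\[
-1-\delta<K_g<-1+\delta,
\]
such that the harmonic map \((M,g)\to(M,h)\) homotopic to the identity
folds.
\end{theorem}

\begin{corollary}\label{cor:LY}
Every closed negatively curved manifold of dimension \(n\geq3\) carries two
negatively curved metrics for which the harmonic map homotopic to the
identity is not injective, is not cellular, and is not a uniform limit of
homeomorphisms. On a suitable finite cover of any closed hyperbolic
\(n\)-manifold, the target metric can be taken hyperbolic and the domain
curvature arbitrarily close to \(-1\).
\end{corollary}

Since topology is not available, the fold has to be found analytically. The
difficulty is that negative curvature leaves little room for changing a
metric, while a \(C^\infty\)-small change keeps a harmonic diffeomorphism a
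diffeomorphism. We therefore let a small change act over very many scales.

First we put a mild cone point into the domain and smooth it at a scale
\(r\). The cone has a reflection \(\sigma\). Its \(n\) harmonic functions
of nearly linear growth split into \(n-1\) even ones of degree \(\alpha\)
and one odd one of degree \(\alpha_n>\alpha\). At scale \(r\), the
renormalized harmonic map \(U_r\) is then almost even:
\[
U_r-U_r\circ\sigma=O(r^{\alpha_n-\alpha}).
\]
If it does not fold, its Jacobian is bounded by a positive power of \(r\),
and its image lies very close to a hypersurface \(\Sigma\).

The normal part of the harmonic map equation says that the second
fundamental form of \(\Sigma\) is orthogonal to the pushforward of the
inverse domain metric. This is one linear condition for each point of a
fibre of the map to \(\Sigma\). We arrange that these conditions force
\(\Sigma\) to be almost totally geodesic. Finally we change the target
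conformally, at the matching scale, by a much smaller power of \(r\). This
change is too weak to disturb the renormalization, but it is strong enough
to exclude such a hypersurface.

For Theorem~\ref{thm:pinched} the cone is replaced by the harmonic maps
\[
H_A(x,y)=\Bigl(Ax,\sqrt{\tfrac{\operatorname{tr}(A^*A)}{n-1}}\;y\Bigr)
\]
of the upper half-space, which are the boundary tangent maps in \cite{Xu}.
There \(A\) is invertible. We let one singular value of \(A\) tend to zero,
and the identity \(|dH_A|^2=n\) keeps the estimates uniform.

Several ingredients have predecessors. Wood \cite{Wood} showed that Lewy's
theorem on the Jacobian of harmonic maps fails in \(\R^3\), and
Briane--Milton--Nesi \cite{BMN} found sign changes for three-dimensional
conductivity equations, with no curvature constraint. Separation of
variables on cones is used as in Cheeger \cite{Cheeger}. The comparison
with harmonic replacements follows the usual method for almost minimizers,
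as in Giaquinta--Giusti \cite{GG}. The slow interpolation between
hyperbolic metrics in Section~\ref{sec:pinched} is a variant of the warping
of Farrell--Jones \cite{FJ}. The new step is to combine almost evenness with
the obstruction of Section~\ref{sec:image}.

% ================================================================
\section{Stability and local changes of the metrics}
% ================================================================

Call a metric \(h\) on \(N\) \emph{admissible} if \(K_h\leq0\) everywhere
and \(K_h<0\) on a nonempty open set. For admissible \(h\) and arbitrary
\(g\), the map \(u_{g,h}\) exists and minimizes energy in its homotopy
class \cite{ES,Hartman}. It is surjective, so by Sard's theorem it has full
rank at a point whose image lies where \(K_h<0\). Hartman's uniqueness
argument therefore still applies. The centre of \(\pi_1(N)\) is trivial, so
\(u_{g,h}\) has a unique \(f_*\)-equivariant lift \(\widetilde u_{g,h}\).

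We use the following standard facts about harmonic maps \(u,u'\) into a
simply connected complete manifold of nonpositive curvature; see
\cite{SYgroups} and \cite[Chapter~8]{GT}.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item The function \(d(u,u')\) is subharmonic, and
\(\Delta d(u,y)^2\geq2|du|^2\) for each point \(y\) of the target.
\item Suppose that the domain metric is within a factor \(2\) of the
Euclidean metric on a coordinate ball \(B_{2\rho}\). The Caccioppoli and
Moser inequalities give, with \(C=C(n)\),
\[
\int_{B_\rho}|du|^2\leq\frac{C}{\rho^{2}}\int_{B_{2\rho}}d(u,y)^2,
\qquad
\sup_{B_\rho}d(u,y)^2\leq\frac{C}{\rho^{n}}\int_{B_{2\rho}}d(u,y)^2.
\]
\item By the Bochner formula, a local energy bound gives an interior
gradient bound. The constant depends on the ellipticity and a lower Ricci
bound of the domain, and not on the target. If both metrics are bounded in
\(C^\infty\), all higher derivatives are bounded as well.
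\end{enumerate}

\begin{lemma}\label{lem:stability}
Suppose that \(g_j\to g\) and \(h_j\to h\) uniformly, where all metrics are
smooth and \(h_j,h\) are admissible. Then the maps \(u_j=u_{g_j,h_j}\) have
bounded energy and converge uniformly to \(u=u_{g,h}\). If moreover
\(h_j=h\), and \(g_j\to g\) in \(C^1\) with uniformly bounded curvature,
then \(u_j\to u\) in \(C^1\).
\end{lemma}

\begin{proof}
\textbf{Step (1).} Let \(E\) be the energy for \((g,h)\). Minimality of
\(u_j\) gives \(\limsup E(u_j)\leq E(u)\). Take a bounded smooth domain
\(\Omega\subset\widetilde M\) containing a fundamental domain and its
translates by a finite generating set \(S\) of \(\pi_1(M)\). By the
Poincar\'e inequality there are points \(y_j\in\widetilde N\) with
\(\int_\Omega d(\widetilde u_j,y_j)^2\leq C\). Equivariance then bounds
\(d(y_j,f_*(s)y_j)\) for \(s\in S\).

Write \(y_j=\lambda_jy_j'\), with \(\lambda_j\in\pi_1(N)\) and \(y_j'\) in a
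fixed compact set. The elements \(\lambda_j^{-1}f_*(s)\lambda_j\) range
over a finite set. Since the centre is trivial, so do the \(\lambda_j\).
Hence \(y_j\) is bounded.

A subsequence of \(\widetilde u_j\) thus converges in
\(L^2_{\mathrm{loc}}\) to an equivariant \(W^{1,2}\) map of energy at most
\(E(u)\). This limit is an equivariant minimizer, hence a smooth harmonic
map \cite{KS}, and so it equals \(\widetilde u\).

\textbf{Step (2).} Apply the second inequality of (F2) to
\(\widetilde u_j\) on a ball about \(x\), with \(y=\widetilde u(x)\). By
Step (1),
\[
\limsup_{j\to\infty}\sup_{B_\rho(x)}
d(\widetilde u_j,\widetilde u(x))\leq C\rho .
\]
As \(\rho\) is arbitrary, the convergence is uniform. Under the additional
hypotheses, (F3) bounds \(du_j\). The \(W^{2,p}\) estimates for the harmonic
map equation then give compactness in \(C^1\).
\end{proof}

Let \(g_S\) be the round metric on \(\Sph\). For any metric \(\gamma\) on
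\(\Sph\), the sectional curvatures of \(dt^2+F(t)^2\gamma\) are convex
combinations of
\begin{equation}\label{eq:warped}
-\frac{F''}{F}
\qquad\text{and}\qquad
\frac{K_\gamma-(F')^2}{F^2}.
\end{equation}
The next lemma uses a familiar logarithmic cutoff; compare \cite{BH}.

\begin{lemma}\label{lem:flatten}
Let \(g\) be negatively curved and let \(p\in M\). There are metrics
\(g_j\to g\) in \(C^1\), with uniformly bounded curvature and equal to
\(g\) outside any prescribed neighbourhood of \(p\), of the following form.
In polar coordinates about \(p\), for some \(0<a<b\) depending on \(j\),
\begin{equation}\label{eq:flat-form}
g_j=dt^2+F(t)^2g_S\ \text{ for }t<b,\qquad
F=t\ \text{ on }[0,a],\qquad F''>0\ \text{ on }(a,b),
\end{equation}
and \(K_{g_j}<0\) outside \(\{t\leq a\}\).
\end{lemma}

\begin{proof}
In normal coordinates at \(p\), both \(g\) and
\(g_0=dt^2+\sinh^2t\,g_S\) are Euclidean to first order. Choose
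\(0\leq\chi_k\leq1\), equal to \(1\) for \(t\leq e^{-2k}\) and to \(0\) for
\(t\geq e^{-k}\), with \(t|D\chi_k|+t^2|D^2\chi_k|\leq C/k\). The metrics
\(g+\chi_k(g_0-g)\) converge to \(g\) in \(C^1\). On the support of
\(\chi_k\), their curvature tensors differ by \(o(1)\) from convex
combinations of those of \(g\) and \(g_0\) at \(p\). So they have negative
and uniformly bounded curvature.

We may therefore assume that \(g=g_0\) for \(t\leq2b\). Let \(\zeta\) be a
smooth nondecreasing function which vanishes exactly on \([0,1]\) and
equals \(1\) on \([2,\infty)\). Solve
\[
F''=\zeta(t/a)\sinh t,\qquad F(0)=0,\qquad F'(0)=1 .
\]
Then \(F'-\cosh t=O(\min\{t,a\}^2)\). As \(a\to0\), the metrics
\(dt^2+F^2g_S\) have bounded curvature by \eqref{eq:warped}. They converge
to \(g_0\) in \(C^1\), and smoothly on \(\{b\leq t\leq2b\}\). Patch them to
\(g_0\) on this annulus.
\end{proof}

\begin{lemma}\label{lem:bump}
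Let \(h\) be a metric with \(K_h\leq0\) and injectivity radius larger than
\(2\ell\) on a closed manifold. Suppose that \(K_h<0\) outside the open ball
\(B(q,\ell)\). Fix a cutoff \(\chi\), equal to \(1\) on \([0,\ell]\) and
supported in \([0,2\ell)\), and put
\[
\omega_{q,s}:=\tfrac12\chi(d_q)\log(s^2+d_q^2),
\qquad d_q=d(q,\cdot),\quad 0<s\leq1 .
\]
Then \(e^{2m\omega_{q,s}}h\) is negatively curved for \(0<m\leq m_0\), where
\(m_0>0\) is independent of \(s\) and locally uniform in \(q\).
\end{lemma}

\begin{proof}
Write \(\omega=\omega_{q,s}\). For an \(h\)-orthonormal pair \(X,Y\), the
new sectional curvature is \(e^{-2m\omega}\) times
\[
K_h(X,Y)-m\bigl(\Hess\omega(X,X)+\Hess\omega(Y,Y)\bigr)
-m^2\bigl(|d\omega|^2-(X\omega)^2-(Y\omega)^2\bigr).
\]
The last bracket is nonnegative. On \(B(q,\ell)\), the comparison
\(\Hess(d_q^2/2)\geq h\) gives
\[
\Hess\omega(X,X)+\Hess\omega(Y,Y)
\geq\frac{2}{s^2+d_q^2}-\frac{2d_q^2}{(s^2+d_q^2)^2}>0 .
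\]
Outside this ball, \(K_h\) has a negative upper bound and \(\omega\) is
bounded in \(C^2\) independently of \(s\).
\end{proof}

% ================================================================
\section{A small Jacobian forces a totally geodesic image}
\label{sec:image}
% ================================================================

Put \(n_0:=n(n-1)/2\), the dimension of the space of symmetric
\((n-1)\times(n-1)\) matrices.

\begin{definition}
Let \(V\) be a smooth map from a Riemannian \(n\)-manifold \((X,g)\) to an
\((n-1)\)-manifold. A \emph{spanning box} for \(V\) is a relatively compact
coordinate box
\[
W=\{(v,y)\}=B\times I\subset\R^{n-1}\times\R,\qquad 0\in B,
\]
with two properties. First, \(V(v,y)=v\) in a chart of the target. Second,
there are \(y_1,\dots,y_{n_0}\in I\) such that the matrices
\(\bigl(g(dv^i,dv^k)\bigr)_{i,k}\) at the points
\((0,y_1),\dots,(0,y_{n_0})\) form a basis of the symmetric matrices.
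\end{definition}

The second property does not depend on the chart of the target.

\begin{lemma}\label{lem:spanning}
Suppose that \(V\) is harmonic and that \(dV\) is onto at \(x_0\). There are
arbitrarily \(C^\infty\)-small changes of \(g\), supported in any given
neighbourhood of \(x_0\), for which \(V\) remains harmonic and has a
spanning box.
\end{lemma}

\begin{proof}
Take coordinates \((v,y)\) centred at \(x_0\) with \(V(v,y)=v\), and let
\(y\) have index \(n\). Put \(a^{IJ}=\sqrt{\det g}\,g^{IJ}\). Since
\(n\geq3\), every positive definite matrix field \(a\) comes from exactly
one metric, namely \(g^{-1}=(\det a)^{-1/(n-2)}a\). The harmonic map
equation is linear in \(a\):
\[
\partial_ka^{ki}+\partial_ya^{ni}+\Gamma^i_{kl}(v)\,a^{kl}=0 .
\]
Here \(i,k,l\leq n-1\), and \(\Gamma^i_{kl}\) are the Christoffel symbols
of the target. For any compactly supported symmetric matrix field
\(c^{ik}\), the equation is also solved by
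\[
\dot a^{ik}=\partial_yc^{ik},\qquad
\dot a^{ni}=\dot a^{in}=-\partial_kc^{ki}-\Gamma^i_{kl}(v)\,c^{kl},
\qquad \dot a^{nn}=0 .
\]
Fix \(n_0\) distinct points on \(\{v=0\}\). By a small choice of \(c\), we
can make any sufficiently small change in the matrices \((a^{ik})\) at
these points. Bases are dense among \(n_0\)-tuples of symmetric matrices,
and \(g(dv^i,dv^k)\) is a positive multiple of \(a^{ik}\).
\end{proof}

If \(\sigma\) is an isometric involution with \(V\circ\sigma=V\) and
\(\sigma x_0\neq x_0\), we make the mirror change near \(\sigma x_0\) as
well. Then \(\sigma\) remains an isometry.

\begin{lemma}\label{lem:image}
Let \(W\) be a spanning box. Let \(h_j\) be a smoothly convergent sequence
of metrics on an open subset of \(\R^{n-1}\times\R=\{(w,z)\}\), with a
metric as its limit. Let \(U_j\) be harmonic maps from \((W,g)\) to these
targets, and assume that
\[
U_j(v,y)\longrightarrow(\Lambda v+w_0,\,z_0)
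\qquad\text{in }C^\infty(\overline W),
\]
where \(\Lambda\) is invertible. Put \(\kappa_j=\sup_W|\det dU_j|\).

Then there are a ball \(B'\) about \(w_0\) and functions \(Z_j\to z_0\) in
\(C^\infty(B')\) such that, for large \(j\), the restriction \(S_j\) of
\(\Hess_{h_j}(z-Z_j(w))\) to the graph of \(Z_j\) satisfies
\begin{equation}\label{eq:small-II}
|S_j|\leq C\kappa_j^{1/2}.
\end{equation}
If \(\kappa_j=0\), this graph is totally geodesic and contains the image
under \(U_j\) of a nonempty open set.
\end{lemma}

\begin{proof}
\textbf{Step (1).} Write \(U_j=(w_j,z_j)\). For large \(j\), the functions
\((w_j,y)\) are coordinates which identify part of \(W\) with a fixed box
\(B'\times I'\), where \(I'\) contains \(y_1,\dots,y_{n_0}\). In these
coordinates \(U_j(w,y)=(w,z_j(w,y))\), so
\(|\partial_yz_j|\leq C\kappa_j\). All derivatives of \(z_j\) are bounded.
Interpolation between \(C^0\) and \(C^4\) gives
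\(\|\partial_yz_j\|_{C^2}\leq C\kappa_j^{1/2}\). With
\(Z_j(w):=z_j(w,y_1)\), we obtain
\begin{equation}\label{eq:near-graph}
\|z_j-Z_j\|_{C^2(B'\times I')}\leq C\kappa_j^{1/2}.
\end{equation}

\textbf{Step (2).} Put \(\Theta_j=z-Z_j(w)\). As \(U_j\) is harmonic,
\[
\Delta_g(\Theta_j\circ U_j)
=\operatorname{tr}_g\bigl(U_j^*\Hess_{h_j}\Theta_j\bigr).
\]
By \eqref{eq:near-graph}, the left side is \(O(\kappa_j^{1/2})\). On the
right side we may replace \(U_j\) by \((w,Z_j(w))\), with an error of the
same order. Hence
\[
\sum_{i,k}(S_j)_{ik}(w)\;g(dw^i,dw^k)(w,y)=O(\kappa_j^{1/2})
\qquad\text{on }B'\times I'.
\]
The first factor does not depend on \(y\). After shrinking \(B'\), the
second factors at \(y=y_1,\dots,y_{n_0}\) form a basis of the symmetric
matrices, uniformly in \(w\in B'\) and in large \(j\). This proves
\eqref{eq:small-II}. Finally, \(S_j\) is a nonzero multiple of the second
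fundamental form of the graph, so the last assertion follows from
\eqref{eq:small-II} and \eqref{eq:near-graph}.
\end{proof}

% ================================================================
\section{Existence of a cone with one degenerating direction}
% ================================================================

On \(\R^n\) write \(x=t\theta\), with \(t=|x|\) and \(\theta\in\Sph\). Let
\(\sigma\) be the reflection \(x_n\mapsto-x_n\). For a metric \(\gamma\) on
\(\Sph\), let \(\varphi_0,\varphi_1,\dots\) be an orthonormal basis of
eigenfunctions, with eigenvalues \(0=\lambda_0<\lambda_1\leq\cdots\). Define
\(\alpha_j\geq0\) by
\[
\alpha_j(\alpha_j+n-2)=\lambda_j .
\]
Then \(t^{\alpha_j}\varphi_j\) and \(t^{2-n-\alpha_j}\varphi_j\) are
harmonic on the cone \(dt^2+t^2\gamma\). Let \(c_n>0\) be the constant for
which \(c_n\theta_j\) has norm one in \(L^2(g_S)\).

\begin{proposition}\label{prop:cone}
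For each small \(\varepsilon>0\) there is a smooth \(\sigma\)-invariant
metric \(g_*\) on \(\R^n\) with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(K_{g_*}\leq0\), and \(g_*=dt^2+t^2\gamma\) for \(t\geq1\), where
\(K_\gamma\leq1\). As \(\varepsilon\to0\), the metric \(g_*\) tends to the
Euclidean metric uniformly on \(\R^n\), and \(\gamma\to g_S\) smoothly.
\item \(\alpha:=\alpha_1=\dots=\alpha_{n-1}<\alpha_n\), and \(\varphi_n\) is
odd under \(\sigma\). As \(\varepsilon\to0\), we have \(\alpha\to1\) and
\(\varphi_j\to c_n\theta_j\) smoothly for \(1\leq j\leq n\).
\item There are \(g_*\)-harmonic functions \(v^1,\dots,v^n\) with
\(v^j-t^{\alpha_j}\varphi_j\to0\) at infinity. The function \(v^n\) is odd,
and \(V=(v^1,\dots,v^{n-1})\) has a spanning box.
\item Let \(U\) be a \(g_*\)-harmonic function on \(\R^n\) with
\(\int_{B_T}|dU|^2\leq CT^{n-2+2\alpha}\) along a sequence \(T\to\infty\).
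Then \(U\) is a linear combination of \(1,v^1,\dots,v^{n-1}\).
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step (1).} Put \(\psi=\frac1n-\theta_n^2\), which has mean zero,
and let \(\gamma'=e^{2\varepsilon'\psi}g_S\). This metric is invariant under
\(O(n-1)\times\langle\sigma\rangle\). The first eigenspace of the round
sphere is the sum of two inequivalent irreducible representations of this
group, spanned by \(\theta_1,\dots,\theta_{n-1}\) and by \(\theta_n\). Each
of them continues smoothly to an eigenspace of \(\gamma'\).

Let \(d=n-1\). Differentiate the Rayleigh quotient at \(\varepsilon'=0\),
using \(|d\theta_j|^2=1-\theta_j^2\). The eigenvalue attached to
\(\theta_j\) has derivative
\[
\frac{(d-2)\int\psi|d\theta_j|^2-d^2\int\psi\theta_j^2}{\int\theta_j^2}
=-(d^2+d-2)\,\frac{\int\psi\theta_j^2}{\int\theta_j^2}.
\]
Now \(\int\psi\theta_n^2=-\int\psi^2<0\) and
\(\sum_j\int\psi\theta_j^2=0\). So the derivative is positive for \(j=n\)
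and negative for \(j<n\). For small \(\varepsilon'>0\), the odd eigenvalue
is therefore the larger one.

\textbf{Step (2).} Choose a smooth convex function \(G\) with \(G=0\) on
\([0,\frac14]\), \(G''>0\) on \((\frac14,\frac34)\), and
\(G(\varrho)=\varrho-\frac12\) for \(\varrho\geq\frac34\). By
\eqref{eq:warped}, the metric
\[
d\varrho^2+(\varrho+\varepsilon G(\varrho))^2g_S
\]
is nonpositively curved, and it is negatively curved for
\(\frac14<\varrho<\frac34\). Replace \(g_S\) by \(\gamma'\) for
\(\varrho\geq\frac35\), interpolating on \([\frac25,\frac35]\). If
\(0<\varepsilon'<\varepsilon\) is small enough in terms of \(\varepsilon\),
both curvature properties persist, and
\(\gamma:=(1+\varepsilon)^2\gamma'\) has \(K_\gamma\leq1\).

For \(\varrho\geq\frac34\) the metric is \(dt^2+t^2\gamma\), where
\(t=\varrho-\varepsilon/(2+2\varepsilon)\). Extend \(t\) to a radial
coordinate which equals \(\varrho\) near \(0\) and tends smoothly to
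\(\varrho\) as \(\varepsilon\to0\). This gives a metric satisfying (a) and
(b), which tends to the Euclidean metric smoothly on compact sets.

\textbf{Step (3).} Let \(\zeta(t)\) vanish for \(t\leq1\) and equal \(1\)
for \(t\geq2\). For \(1\leq j\leq n\), the function
\[
\zeta\,t^{\alpha_j}\varphi_j+(1-\zeta)c_nx_j
\]
has a Laplacian which is supported in \(\overline B_2\) and tends smoothly
to zero with \(\varepsilon\). The Green function is uniformly comparable to
\(|x-x'|^{2-n}\) \cite{LSW}. Correcting by a Green potential gives a
harmonic function \(v^j\) with the required asymptotics. It is unique by
the maximum principle, so it is even for \(j<n\) and odd for \(j=n\).
Moreover \(v^j\to c_nx_j\) in \(C^1_{\mathrm{loc}}\).

Thus \(dV\) is onto on \(B_1\) when \(\varepsilon\) is small. Apply
Lemma~\ref{lem:spanning}, symmetrically, at a point of the negatively
curved annulus where \(x_n\neq0\). A sufficiently small change preserves
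(a) and (b), and \(V\) stays harmonic. Let \(g_*\) be the resulting metric,
and construct \(v^n\) again for it. This proves (c).

\textbf{Step (4).} Let \(U\) be as in (d). For \(t\geq1\),
\[
\int_{\Sph}U(t\theta)\varphi_j(\theta)\,d\mathrm{vol}_\gamma
=A_jt^{\alpha_j}+A_j't^{2-n-\alpha_j}.
\]
The energy bound forces \(A_j=0\) whenever \(\alpha_j>\alpha\). After
subtracting a constant and \(\sum_{j=1}^{n-1}A_jv^j\), we are left with a
harmonic function having only decaying modes. It tends to zero at infinity,
and so it vanishes.
\end{proof}

% ================================================================
\section{Renormalization of the harmonic map at the cone point}
\label{sec:renorm}
% ================================================================

We return to the setting of Theorem~\ref{thm:main}. Choose \(\ell>0\) such
that \(4\ell\) is smaller than \(\delta\) and than both injectivity radii.
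All metrics below are nonpositively curved and as \(C^0\)-close to the
original ones as we wish. Their injectivity radii, being half the length of
a shortest noncontractible loop, thus exceed \(2\ell\).

We begin with a normalization. Apply Lemma~\ref{lem:flatten} to \(h\),
inside a ball of radius \(\ell/4\), and call the result \(h\) again. It has
an open flat ball \(\mathcal O\), which we identify with a ball in \(\R^n\).
By Sard's theorem there is \(p\in M\) at which \(u_{g,h}\) has full rank and
takes a value in \(\mathcal O\). Now apply Lemma~\ref{lem:flatten} to \(g\)
inside \(B(p,\ell/4)\), and call the result \(g\) again. By
Lemma~\ref{lem:stability}, we can preserve both properties of \(p\).

Thus \(g\) has the form \eqref{eq:flat-form} in coordinates centred at
\(p=0\). Put \(u=u_{g,h}\), and fix \(R<a/2\) with
\(u(\overline B_{2R})\subset\mathcal O\). On \(B_{2R}\) the components of
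\(u\) are Euclidean harmonic functions. Therefore
\begin{equation}\label{eq:A0}
R^{-1}\int_{\Sph}u(R\theta)\,c_n\theta_j\,d\theta
=c_n^{-1}\partial_ju(0).
\end{equation}
Let \(A_0:\R^{n-1}\to\R^n\) be the injective linear map whose columns are
the vectors \eqref{eq:A0} with \(j<n\). Let \(\nu\) be a unit normal to its
image. Fix \(\delta_1>0\) such that
\begin{equation}\label{eq:delta1}
|A-A_0|\leq2\delta_1
\quad\Longrightarrow\quad
A\text{ is injective and }\nu\notin A(\R^{n-1}).
\end{equation}
Fix also a closed ball \(\mathcal Q\subset\mathcal O\) centred at \(u(0)\).

We now define the new metrics. Let \(g_*\) be given by
Proposition~\ref{prop:cone}, and let \(r=2^{-k}R\) be small. On
\(\{t\leq a\}\), let \(g_r\) be the metric whose coefficients at \(x\) are
those of \(g_*\) at \(x/r\). It equals \(dt^2+t^2\gamma\) for \(t\geq r\).
Continue it as \(dt^2+F^2\gamma\), and interpolate from \(\gamma\) back to
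\(g_S\) on a fixed compact subinterval of \((a,b)\). For small
\(\varepsilon\), formula \eqref{eq:warped} shows that \(K_{g_r}\leq0\), with
strict inequality outside \(\{t\leq a\}\). As \(\varepsilon\to0\), we have
\(g_r\to g\) in \(C^0\), uniformly in \(r\).

For \(q\in\mathcal Q\), put
\begin{equation}\label{eq:parameters}
s:=r^\alpha,\qquad m:=r^{(\alpha_n-\alpha)/8},\qquad
h_{r,q}:=e^{2m\omega_{q,s}}h .
\end{equation}
For fixed \(\varepsilon\) and small \(r\), this metric is negatively curved
by Lemma~\ref{lem:bump}. Its \(C^0\)-distance from \(h\) is
\(O(m|\log r|)\), which tends to zero with \(r\). Write \(u_{r,q}\) for the
harmonic map of the pair \((g_r,h_{r,q})\).

\begin{proposition}\label{prop:limit}
Fix a sufficiently small \(\varepsilon\). There are points
\(q_r\in\mathcal Q\) such that the maps
\[
U_r(x):=\frac{u_{r,q_r}(rx)-q_r}{s},\qquad x\in B_{R/r},
\]
have the following properties as \(r\to0\) along a subsequence.
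\begin{enumerate}[label=\textup{(\alph*)}]
\item \(U_r\) is harmonic from \(g_*\) to the metric
\(e^{2m\omega_*}|dY|^2\) on \(\R^n\), where
\(\omega_*(Y)=\frac12\log(1+|Y|^2)\).
\item \(U_r\to A(V-V(0))+\nu\) in \(C^\infty_{\mathrm{loc}}(\R^n)\), where
\(|A-A_0|\leq2\delta_1\).
\item \(|U_r-U_r\circ\sigma|\leq C_T\,m^8\) on each ball \(B_T\).
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step (1).} For a map \(u'\) from \(B_{2R}\) to \(\mathcal O\) and
for \(j\geq1\), put
\[
\mathsf b_j(\rho):=\rho^{-\alpha}\int_{\Sph}
u'(\rho\theta)\varphi_j(\theta)\,d\mathrm{vol}_\gamma\in\R^n,
\qquad
|\mathsf b(\rho)|^2:=\sum_{j\geq1}\alpha_j|\mathsf b_j(\rho)|^2 .
\]
By Lemma~\ref{lem:stability}, Proposition~\ref{prop:cone}(a),(b) and
\eqref{eq:A0}, we can fix \(\varepsilon\) so that the following holds for
all small \(r\) and all \(q\in\mathcal Q\). The map \(u'=u_{r,q}\) has
bounded energy and sends \(\overline B_{2R}\) into \(\mathcal O\). The point
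\(u_{r,q}(0)-s\nu\) lies in \(\mathcal Q\). Finally,
\begin{equation}\label{eq:outer}
\bigl|(\mathsf b_1(R),\dots,\mathsf b_{n-1}(R))-A_0\bigr|\leq\delta_1 .
\end{equation}
From now on constants may depend on \(\varepsilon\), but not on \(r\).

The self-map \(q\mapsto u_{r,q}(0)-s\nu\) of \(\mathcal Q\) is continuous by
Lemma~\ref{lem:stability}. Let \(q_r\) be a fixed point, given by Brouwer's
theorem, and write \(u_r=u_{r,q_r}\). Then
\begin{equation}\label{eq:centre}
U_r(0)=\nu .
\end{equation}
Part (a) follows by rescaling, because constant factors in the two metrics
do not affect harmonicity. Below, \(\mathsf b\) refers to \(u_r\).

\textbf{Step (2).} Let \(\|\cdot\|_\rho^2\) be the Dirichlet integral over
\(B_\rho\), computed with the cone metric \(dt^2+t^2\gamma\) and the
Euclidean metric on \(\mathcal O\). Let \(\mathcal H_\rho u_r\) be the
harmonic extension of \(u_r|_{\partial B_\rho}\) on the cone. Explicitly,
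\begin{equation}\label{eq:extension}
\begin{aligned}
\mathcal H_\rho u_r&=\text{const}+\rho^\alpha\sum_{j\geq1}
\mathsf b_j(\rho)(t/\rho)^{\alpha_j}\varphi_j,\\
\|\mathcal H_\rho u_r\|_\rho^2&=\rho^{n-2+2\alpha}|\mathsf b(\rho)|^2 .
\end{aligned}
\end{equation}

Let \(4r\leq\rho\leq R\). The extension takes values in the convex set
\(\mathcal O\), so it is a competitor for the energy of \(u_r\). The metric
\(g_r\) agrees with the cone metric outside \(B_r\) and is comparable to it
inside. Minimality of \(u_r\) therefore gives
\[
\|u_r\|_\rho^2\leq(1+Cm|\log r|)\,\|\mathcal H_\rho u_r\|_\rho^2
+C\|u_r\|_r^2+C\|\mathcal H_\rho u_r\|_r^2 .
\]
By \eqref{eq:extension},
\(\|\mathcal H_\rho u_r\|_r^2\leq(r/\rho)^{n-2}
\|\mathcal H_\rho u_r\|_\rho^2\). Let \(y\) be the mean of \(u_r\) over
\(B_\rho\). Then (F2) and the Poincar\'e inequality give
\[
\|u_r\|_r^2\leq Cr^{n-2}\sup_{B_{\rho/2}}d(u_r,y)^2
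\leq C(r/\rho)^{n-2}\|u_r\|_\rho^2 .
\]
Since \(n\geq3\), this term can be absorbed when \(\rho\geq Lr\) and \(L\)
is a large constant. Using the orthogonality of \(\mathcal H_\rho u_r\) and
\(u_r-\mathcal H_\rho u_r\), we obtain
\begin{equation}\label{eq:almost-min}
\|u_r-\mathcal H_\rho u_r\|_\rho^2
\leq C\bigl(m|\log r|+r/\rho\bigr)\|\mathcal H_\rho u_r\|_\rho^2,
\qquad Lr\leq\rho\leq R .
\end{equation}

\textbf{Step (3).} Let \(\mathsf D\) multiply the \(j\)-th entry of a
sequence by \(2^{\alpha-\alpha_j}\). It has norm one and fixes the first
\(n-1\) entries. The coefficients of \(\mathcal H_\rho u_r\) at radius
\(\rho/2\) are \(\mathsf D\mathsf b(\rho)\). Harmonic extension does not
increase the Dirichlet integral. So \eqref{eq:extension} and
\eqref{eq:almost-min} imply
\[
|\mathsf b(\rho/2)-\mathsf D\mathsf b(\rho)|\leq e(\rho)|\mathsf b(\rho)|,
\qquad
e(\rho):=C\bigl((m|\log r|)^{1/2}+(r/\rho)^{1/2}\bigr).
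\]
There are \(O(|\log r|)\) radii \(\rho=2^{-i}R\) in \([Lr,R]\). The sum of
the corresponding errors is at most
\[
e_*:=C\bigl(m^{1/2}|\log r|^{3/2}+L^{-1/2}\bigr).
\]
By induction, for all these radii,
\[
|\mathsf b(2^{-i}R)-\mathsf D^i\mathsf b(R)|
\leq(\exp(e_*)-1)\,|\mathsf b(R)| .
\]
The energy bound controls \(|\mathsf b(R)|\), and \(m\) is a positive power
of \(r\). We can therefore fix \(L\) such that, for all small \(r\) and all
such radii \(\rho\),
\begin{equation}\label{eq:inner}
\bigl|(\mathsf b_1(\rho),\dots,\mathsf b_{n-1}(\rho))-A_0\bigr|
\leq2\delta_1,
\qquad
\|u_r\|_\rho^2\leq C\rho^{n-2+2\alpha}.
\end{equation}
Here we used \eqref{eq:outer} for the first inequality, and
\eqref{eq:extension} and \eqref{eq:almost-min} for the second.

\textbf{Step (4).} By \eqref{eq:inner},
\(\int_{B_T}|dU_r|^2\leq CT^{n-2+2\alpha}\) whenever \(T\) is a power of two
in \([L,R/r]\). Together with \eqref{eq:centre} and (F3), this gives a
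subsequence converging in \(C^\infty_{\mathrm{loc}}\). Since \(m\to0\), the
limit \(U\) is a vector of \(g_*\)-harmonic functions, and it satisfies the
same energy bound. Proposition~\ref{prop:cone}(d) and \eqref{eq:centre} give
\(U=A(V-V(0))+\nu\). The \(j\)-th column of \(A\) is
\[
\lim_{T\to\infty}T^{-\alpha}\int_{\Sph}U(T\theta)\varphi_j\,
d\mathrm{vol}_\gamma
=\lim_{T\to\infty}\lim_{r\to0}\mathsf b_j(Tr).
\]
Hence (b) follows from \eqref{eq:inner}.

\textbf{Step (5).} The reflection \(\sigma\) is an isometry of \(g_r\) on
\(B_{2R}\). By (F1), the function
\[
d_\sigma(x):=d\bigl(\widetilde u_r(x),\widetilde u_r(\sigma x)\bigr)
\]
is subharmonic there. It vanishes on \(\{x_n=0\}\). Near \(\partial B_R\)
the metric \(g_r\) does not depend on \(r\), so (F3) gives
\(d_\sigma\leq C|x_n|\) on \(\partial B_R\).

The function \(v_r(x)=r^{\alpha_n}v^n(x/r)\) is odd and \(g_r\)-harmonic. By
Proposition~\ref{prop:cone}(c) and interior estimates, it converges to
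\(R^{\alpha_n}\varphi_n\) in \(C^1(\partial B_R)\). Since \(\varphi_n\) is
\(C^1\)-close to \(c_n\theta_n\), we have \(v_r\geq cx_n\) on the upper half
of \(\partial B_R\), with \(c>0\). The maximum principle on the upper half
ball gives \(d_\sigma\leq Cv_r\). Thus \(d_\sigma\leq C_Tr^{\alpha_n}\) on
\(B_{Tr}\). Dividing by \(s\) and using \eqref{eq:parameters} proves (c).
\end{proof}

% ================================================================
\section{Degeneration of the boundary tangent maps}
\label{sec:pinched}
% ================================================================

This section prepares the proof of Theorem~\ref{thm:pinched}. Write the
upper half-space as
\[
\Hn=\{(\xi,z,y):\xi\in\R^{n-2},\ z\in\R,\ y>0\},
\qquad
h=\frac{|d\xi|^2+dz^2+dy^2}{y^2},
\]
and let \(\sigma\) now be the reflection \(z\mapsto-z\). We write
\(\tau(\phi)\) for the tension field of a map \(\phi\), and \(s_2(\phi)\)
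for the second largest singular value of \(d\phi\). The following
inequality is standard; compare \cite{SYgroups}.

\begin{lemma}\label{lem:distance}
Let \(u\) and \(\phi\) be maps from a Riemannian manifold to \(\Hn\). Assume
that \(u\) is harmonic and \(s_2(\phi)\geq\frac14\). Wherever
\(d=d(u,\phi)\) is positive,
\[
\Delta d\geq\tfrac1{16}\tanh(d/2)-|\tau(\phi)| .
\]
\end{lemma}

\begin{proof}
Let \(X,Y\) be vectors at the two ends of a geodesic of length \(d\), and
identify their normal parts by parallel transport. The Hessian of the
distance function on \((X,Y)\) equals
\[
\frac{\cosh d\,(|X^\perp|^2+|Y^\perp|^2)-2\langle X^\perp,Y^\perp\rangle}
{\sinh d}
\geq\tanh(d/2)\,|Y^\perp|^2 .
\]
Take the trace, and use \(\sum_i|d\phi(e_i)^\perp|^2\geq s_2(\phi)^2\).
\end{proof}

For \(0\leq\eta\leq1\), put
\[
H_\eta(\xi,z,y):=(\xi,\eta z,c_\eta y),
\qquad c_\eta^2=\frac{n-2+\eta^2}{n-1}.
\]
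By the computation in \cite[Section~6]{Xu}, this map is harmonic. Its
singular values are \(1/c_\eta\), with multiplicity \(n-2\), together with
\(\eta/c_\eta\) and \(1\). The case \(\eta=0\) follows by continuity. In
particular
\begin{equation}\label{eq:H-eta}
|dH_\eta|^2=n,\qquad s_2(H_\eta)\geq1 .
\end{equation}
The map \(H_1\) is the identity. The map \(H_0\) is a \(\sigma\)-invariant
harmonic submersion onto the hyperplane \(\{z=0\}\).

Given \(\delta>0\), use Lemma~\ref{lem:spanning} to fix a
\(\sigma\)-invariant metric \(\widehat g\), equal to \(h\) outside a compact
set, for which \(H_0\) is harmonic and has a spanning box. We take
\(\widehat g\) so close to \(h\) that \(|K_{\widehat g}+1|<\delta\) and
\(|\widehat g-h|<\frac1{10}\).

Next we bend the hyperplane. For \(0\leq\beta\leq\frac1{10}\), define
\[
T_\beta(\xi,z,y):=\bigl(\xi,\ z+\beta\sqrt{|\xi|^2+y^2},\ y\bigr),
\qquad
\Phi_{\eta,\beta}:=T_\beta\circ H_\eta .
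\]
In the orthonormal frame \(y\partial_{\xi_i},y\partial_z,y\partial_y\), the
matrix of \(dT_\beta\) is the identity plus \(\beta\) times a matrix of norm
one. The latter is independent of \(z\), and all its derivatives along the
frame are bounded. Hence \(|\nabla dT_\beta|\leq C\beta\). By
\eqref{eq:H-eta}, with \(h\) as the domain metric,
\begin{equation}\label{eq:Phi}
|\tau(\Phi_{\eta,\beta})|\leq C\beta,
\qquad s_2(\Phi_{\eta,\beta})\geq\tfrac12,
\end{equation}
where \(C\) is independent of \(\eta\) and \(\beta\). If \(\beta>0\) and
\(\eta\) is small in terms of \(\beta\), then \eqref{eq:Phi} also holds with
\(\widehat g\) as the domain metric. Indeed, \(H_0\) is harmonic for
\(\widehat g\), and \(H_\eta\to H_0\) smoothly on compact sets.

\begin{proposition}\label{prop:bent}
Suppose that Theorem~\ref{thm:pinched} fails for \(n\) and \(\delta\). Then
for each small \(\beta>0\) there is a harmonic map
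\(U_\beta:(\Hn,\widehat g)\to(\Hn,h)\) such that
\[
\Jac U_\beta\geq0,
\qquad
d(U_\beta,\Phi_{0,\beta})\leq C\beta\quad\text{on }\Hn,
\]
with \(C\) independent of \(\beta\).
\end{proposition}

\begin{proof}
\textbf{Step (1).} Fix \(\beta\) and a small \(\eta>0\), and write
\(\Phi=\Phi_{\eta,\beta}\). For \(0\leq\lambda\leq1\), let \(G_\lambda\) be
the pushforward of \(h\) under the diffeomorphism
\(\Phi_{1-\lambda+\lambda\eta,\,\lambda\beta}\). Each \(G_\lambda\) is
hyperbolic, and \(G_0=h\). In the frame above, the matrices of
\(G_\lambda\) are uniformly positive definite. All their derivatives, along
the frame and in \(\lambda\), are bounded by constants depending on
\(\eta\).

Fix \(o\in\Hn\) and a cutoff \(0\leq\chi\leq1\) which equals \(1\) on
\([0,1]\) and vanishes on \([2,\infty)\). For large \(L\), define
\[
G_x:=(G_{\lambda(x)})_x,\qquad \lambda(x)=\chi\bigl(d(o,x)/L\bigr).
\]
On \(B(o,L)\) we have \(G=\Phi_*h\), and there we replace it by
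\(\Phi_*\widehat g\). At any point \(x\) outside \(B(o,L)\), the two-jet of
\(G\) differs from that of the fixed metric \(G_{\lambda(x)}\) by
\(O_\eta(1/L)\). If \(L\) is large in terms of \(\eta\) and \(\beta\), it
follows that \(|K_G+1|<\delta\). By \eqref{eq:Phi}, the identity map
\((\Hn,G)\to(\Hn,h)\) then satisfies
\begin{equation}\label{eq:identity}
|\tau(\mathrm{id})|\leq C\beta,\qquad s_2(\mathrm{id})\geq\tfrac14,
\end{equation}
with \(C\) independent of \(\eta,\beta,L\). Also \(G=h\) outside
\(B(o,2L)\).

\textbf{Step (2).} By assumption, the conclusion of
Theorem~\ref{thm:pinched} fails for some closed hyperbolic manifold \(M\)
with an embedded ball of radius \(3L\). Put the metric \(G\) on this ball.
The harmonic map \(u:(M,G)\to(M,h)\) homotopic to the identity does not
fold, so \(\Jac\widetilde u\geq0\).

The function \(d(\widetilde u,\mathrm{id})\) descends to \(M\). At its
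maximum, Lemma~\ref{lem:distance} and \eqref{eq:identity} give
\(d(\widetilde u,\mathrm{id})\leq C\beta\), provided \(\beta\) is small. So
\(\widetilde u\circ\Phi\) is \(\widehat g\)-harmonic on
\(\Phi^{-1}(B(o,L))\), has nonnegative Jacobian, and stays within
\(C\beta\) of \(\Phi\).

Now let \(\eta\to0\), and let \(L\to\infty\) so fast that these domains
exhaust \(\Hn\). By (F2) and (F3), a subsequence converges in
\(C^\infty_{\mathrm{loc}}\). Its limit is the required map.
\end{proof}

% ================================================================
\section{Folding and the Lawson--Yau conjecture}
% ================================================================

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step (1).} We use the notation of Section~\ref{sec:renorm}. We
claim that \(u_r\) folds for all small \(r\) in the subsequence of
Proposition~\ref{prop:limit}. If not, pass to a further subsequence along
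which \(J_r:=\det dU_r\) does not change sign.

By Proposition~\ref{prop:limit}(b),(c) and interpolation between \(C^0\) and
\(C^2\),
\[
\|U_r-U_r\circ\sigma\|_{C^1(B_T)}\leq C_Tm^4 .
\]
Since \(\det d(U_r\circ\sigma)=-J_r\circ\sigma\), it follows that
\(|J_r+J_r\circ\sigma|\leq C_Tm^4\). The two summands have the same sign,
and so
\begin{equation}\label{eq:small-J}
|J_r|\leq C_Tm^4\qquad\text{on }B_T .
\end{equation}

\textbf{Step (2).} By \eqref{eq:delta1}, the set \(\nu+A(\R^{n-1})\) is an
affine hyperplane which misses the origin. Rotate the target coordinates to
\(Y=(w,z)\), so that this hyperplane becomes \(\{z=z_0\}\) with
\(z_0\neq0\). The function \(\omega_*\) is unchanged.

Apply Lemma~\ref{lem:image} on the spanning box of \(V\). By
\eqref{eq:small-J}, we obtain functions \(Z_r\to z_0\) on a ball
\(B'\subset\R^{n-1}\) with \(S_r=O(m^2)\). For the metric
\(e^{2m\omega_*}|dY|^2\), the Hessian of a function \(\Theta\) is
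\[
D^2\Theta-m\,(d\omega_*\otimes d\Theta+d\Theta\otimes d\omega_*)
+m\langle D\omega_*,D\Theta\rangle\,|dY|^2 .
\]
Take \(\Theta=z-Z_r(w)\) and restrict to the graph, where \(d\Theta\)
vanishes. This gives, uniformly on \(B'\),
\[
(S_r)_{ik}=-\partial_i\partial_kZ_r+m\bigl(\mu(w)\,\delta_{ik}+o(1)\bigr),
\]
where
\[
\mu(w):=\partial_z\omega_*(w,z_0)=\frac{z_0}{1+|w|^2+z_0^2}.
\]
Consequently
\begin{equation}\label{eq:codazzi}
m^{-1}\partial_i\partial_kZ_r\longrightarrow\mu\,\delta_{ik}
\qquad\text{uniformly on }B'.
\end{equation}

Fix an index \(i\). Since \(n-1\geq2\), there is an index \(k\neq i\). The
identity
\(\partial_i(\partial_k\partial_kZ_r)=\partial_k(\partial_i\partial_kZ_r)\)
passes to the limit in \eqref{eq:codazzi} in the sense of distributions,
and yields \(\partial_i\mu=0\). So \(\mu\) is constant on \(B'\). This is
false because \(z_0\neq0\), and the claim follows.

\textbf{Step (3).} Fix a small \(r\) for which \(u_r\) folds, and put
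\(h'=h_{r,q_r}\). This metric is negatively curved. The metric \(g_r\) is
nonpositively curved, and negatively curved outside \(\{t\leq a\}\). Apply
Lemma~\ref{lem:bump} to \(g_r\), with centre \(p\), with \(s=1\), and with a
very small amplitude. This gives a negatively curved metric \(g'\)
arbitrarily \(C^\infty\)-close to \(g_r\). By the \(C^1\) part of
Lemma~\ref{lem:stability}, the map \(u_{g',h'}\) still folds.

Each change of metric was arbitrarily small in \(C^0\). On each manifold,
all changes took place in one ball of radius \(4\ell<\delta\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pinched}]
\textbf{Step (1).} Suppose that the theorem fails, and let \(U_\beta\) be
given by Proposition~\ref{prop:bent}. By (F2) and (F3), the derivatives of
\(U_\beta\) of each order are bounded on \(\Hn\), uniformly in \(\beta\).
Interpolation shows that \(U_\beta\) is uniformly \(C^1\)-close to
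\(\Phi_{0,\beta}\) when \(\beta\) is small. In particular
\(s_2(U_\beta)\geq\frac14\).

The map \(U_\beta\circ\sigma\) is also harmonic. Since
\(\Phi_{0,\beta}\circ\sigma=\Phi_{0,\beta}\), the function
\(d=d(U_\beta\circ\sigma,U_\beta)\) is bounded. By Lemma~\ref{lem:distance},
\(\Delta d\geq\frac1{16}\tanh(d/2)\) wherever \(d>0\). The Omori--Yau
maximum principle \cite{YauMax} gives \(d\equiv0\). Thus \(U_\beta\) is
even, and its Jacobian is odd. Being nonnegative, the Jacobian vanishes
identically.

\textbf{Step (2).} As \(\beta\to0\), the maps \(U_\beta\) converge to
\(H_0\) smoothly on compact sets. Apply Lemma~\ref{lem:image} with
\(w=(\xi,y)\) and \(\kappa_j=0\). For some small \(\beta>0\), the map
\(U_\beta\) sends a nonempty open set into a totally geodesic hypersurface,
and hence into a hyperplane \(\Pi\) of \(\Hn\).

Let \(\psi\) be the hyperbolic sine of the signed distance to \(\Pi\). Then
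\(\Hess\psi=\psi h\), and so
\[
\Delta(\psi\circ U_\beta)=|dU_\beta|^2\,(\psi\circ U_\beta).
\]
By unique continuation \cite{Aronszajn}, \(U_\beta(\Hn)\subset\Pi\). The
image of \(\Phi_{0,\beta}\) therefore lies within bounded distance of
\(\Pi\). It follows that the ideal boundary of \(\Pi\) contains the cone
\[
\{(\xi,z):z=\beta|\xi|\}\subset\R^{n-1}.
\]
This cone is unbounded and spans \(\R^{n-1}\) affinely. So it lies in no
round sphere and in no affine hyperplane, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LY}]
Apply Theorem~\ref{thm:main} to the identity map, and let \(u\) be the
resulting harmonic map. Its lift is proper and has degree one. The set
where \(\Jac\widetilde u<0\) has a nonempty open image, which contains a
regular value \(\widetilde y\). The signs of the Jacobian at the preimages
of \(\widetilde y\) add up to one, and one of them is negative. So there
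are at least three preimages. They project to distinct points of \(M\),
because \(\widetilde u\) is equivariant and the deck group acts freely.

Hence \(u\) has a regular value \(y\) whose fibre is finite and has at least
three points. In particular \(u\) is not injective. It is not cellular,
because cellular sets are connected. By the stability of local degree,
every map uniformly close to \(u\) takes the value \(y\) near each point of
this fibre. So no such map is a homeomorphism.

Finally, the fundamental group of a closed hyperbolic manifold is
residually finite. The manifold therefore has finite covers of arbitrarily
large injectivity radius. Theorem~\ref{thm:pinched} applies to them, and
the same argument finishes the proof.
\end{proof}

\begin{remark}[Why surfaces are different]
When \(n=2\), the hypersurface of Lemma~\ref{lem:image} is a curve, and it
can always be a geodesic. Correspondingly, \eqref{eq:codazzi} is a single
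ordinary differential equation with no compatibility condition. This agrees
with the theorems of Schoen--Yau and Sampson. From dimension three on, the
equation for a totally geodesic hypersurface is overdetermined, and a small
change of the target removes its solutions near a given hyperplane.
\end{remark}

\end{document}
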